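\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\dist}{dist}

\title[Hard ball collisions in arbitrary dimension]{The number of hard ball collisions\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K(n)$ be the largest number of elastic collisions among $n$ identical balls in a Euclidean space of any dimension. We prove that
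$c\,n\log n\le \log K(n)\le C\,n(\log n)^2$.
The previous lower and upper bounds on $\log K(n)$ were of orders $n$ and $n^2\log n$. Our superexponential examples live in dimension of order $\log n$. The upper bound comes from an estimate for the number of reflections in a polyhedral cone whose exponent is determined by the solid angle of the cone rather than by the number of its faces.
\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

This article has three goals:

(i) to show that $n$ identical hard balls collide at most $\exp(Cn(\log n)^2)$ times, whatever the dimension of the space,

(ii) to construct systems of $n$ identical balls with $n^{cn}$ collisions, and

(iii) to bound the number of reflections in a polyhedral cone in terms of its solid angle, with an application to pinned balls.

\subsection{Review of known results}

Vaserstein \cite{Vas79}, answering a question of Sinai, proved that finitely many balls moving freely in $\R^d$ collide only finitely many times. Burago, Ferleger and Kononenko \cite{BFK98} found a bound that depends neither on the initial conditions nor on $d$. If $\mu$ is the ratio of the largest mass to the smallest one and $\rho$ is the corresponding ratio of radii, then $n$ balls undergo at most
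\begin{align}\label{eq:bfk}
\left(32\sqrt{\mu}\,\rho\, n^{3/2}\right)^{n^2}
\end{align}
collisions. The exponent comes from an induction on the number of pairs of balls that can collide.

Write $K(n,d)$ for the largest number of collisions among $n$ identical balls in $\R^d$, and put $K(n)=\sup_d K(n,d)$. Burdzy and Duarte \cite{BD18} conjectured that \eqref{eq:bfk} is not sharp. They obtained the dimension-free bound $n^{(5/2+\eps)n}$, for large $n$, under the extra hypothesis that all other gaps exceed $n^{-n}$ whenever two balls collide. With no such hypothesis, Burdzy \cite{Bur21} proved that $\log K(n,d)\le C5^d n\log n$. His proof bounds the number of pairs that can collide in a short time, and it gives no gain over \eqref{eq:bfk} once $5^d\ge n$.

In the other direction, $K(n,2)>n^3/27$ for $n\geq 3$ by \cite{BD19}. Burago and Ivanov \cite{BI21} proved that
\begin{align}\label{eq:bi}
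K(n,3)\ge 2^{\lfloor n/2\rfloor}\quad\text{and}\quad K(n,n-1)\ge 2^{n-1}-1\qquad\text{for } n\ge3,
\end{align}
and Qiu \cite{Qiu26} recently extended the first of these inequalities to the plane. We know of no earlier example with superexponentially many collisions of identical balls. Thus the known estimates for $K(n)$ were
\[
c\,n\le \log K(n)\le C\,n^2\log n .
\]

\subsection{New results}

Throughout, $c$ and $C$ are positive absolute constants. Simultaneous collisions are excluded, as usual; see Section \ref{se:notation}.

\begin{theorem}\label{th:upper}
Consider $n\ge2$ balls in $\R^d$, where $d$ is arbitrary. If the ratios of their masses are at most $\mu$ and the ratios of their radii are at most $\rho$, then the number of collisions is at most
\[
(n\mu\rho)^{C\mu n\log n}.
\]
\end{theorem}

For bounded $\mu$, this replaces the exponent $n^2$ in \eqref{eq:bfk} with $O(n\log n)$. The next theorem shows that little room is left for further improvement.

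\begin{theorem}\label{th:lower}
For all $n\ge3$ and $d\ge3$,
\[
K(n,d)\ge \exp\bigl(c\,n\min(d,\log n)\bigr).
\]
\end{theorem}

In particular, the rate $\liminf_n n^{-1}\log K(n,d)$ grows at least linearly with $d$. The two theorems determine $\log K(n)$ up to one factor of $\log n$.

\begin{corollary}\label{co:main}
For $n\ge3$,
\[
c\,n\log n\le \log K(n)\le C\,n(\log n)^2 .
\]
The same bounds hold for $\log K(n,d)$ whenever $d\ge\max(3,\log n)$.
\end{corollary}

We do not know whether either inequality is sharp. Burdzy and Duarte \cite{BD18} thought it likely that the number of collisions never reaches the threshold $n^{(5/2+\eps)n}$. Corollary \ref{co:main} shows that growth of the form $n^{cn}$ does occur, but our constant is smaller than $5/2$.

Theorem \ref{th:upper} rests on a general estimate for cones. Let $\gamma$ be the standard Gaussian measure on a Euclidean space, so that $\gamma(\calC)$ is the normalized solid angle of a cone $\calC$. Suppose that $(\nu_e)_{e\in E}$ are at most $\ell$ unit vectors, $w$ is a unit vector, $\kappa\in(0,1]$, $\alpha\in(0,1/2]$, and
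\begin{align}\label{eq:cone}
\nu_e\cdot w\ge\kappa\ \text{ for all } e,\qquad
\gamma(\calC)\ge\alpha,\ \text{ where }\ \calC=\{y:\nu_e\cdot y\ge0 \text{ for all } e\}.
\end{align}
We put
\begin{align}\label{eq:H}
H=1+2\log(1/\alpha),\qquad \theta=\frac{\kappa^2}{\sqrt{2H}},\qquad
N_*=\left(\frac{164\,\ell^2}{\theta\kappa^2}\right)^{3H}.
\end{align}
A \emph{folding} replaces a vector $v$ with $v-2(v\cdot\nu_e)\nu_e$, for some $e$ such that $v\cdot\nu_e<0$.

\begin{theorem}\label{th:cone}
Under \eqref{eq:cone}, at most $N_*$ successive foldings can be applied to any vector. In particular, a billiard trajectory in $\calC$ has at most $N_*$ reflections.
\end{theorem}

The existence of a uniform bound for a polyhedral cone is due to Sinai \cite{Sin78}. In the explicit bounds of \cite{BFK98} for billiards and of \cite{BD22} for foldings, the exponent is proportional to $\ell$. Here $\ell$ appears only in the base.

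In the pinned ball model of \cite{ABD18}, identical balls stay at fixed positions. Touching pairs, selected in an arbitrary order, update their velocities by the elastic collision rule whenever these velocities make them approach. The dimension-free bound for this model in \cite{BD22} has the form $n^{Cn^2}$.

\begin{corollary}\label{co:pinned}
A system of $n\ge2$ pinned balls, in any dimension, undergoes at most $\exp(Cn(\log n)^2)$ collisions.
\end{corollary}

The upper bound has three ingredients. First, the velocities that move $n$ identical balls away from each other form a cone of solid angle at least $1/n!$, in every dimension. Second, this allows us to attach to each collision a label consisting of only $O(n\log n)$ pairs of balls, which control all other pairs in a suitable sense. Third, collisions with a given label can be counted by an induction that runs over the pairs in the label only. For the lower bound, we run the doubling mechanism of \cite{BI21} on a packing with order $n\log n$ nearly orthogonal contacts.

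Section \ref{se:notation} fixes notation. Section \ref{se:angles} contains the estimate for the solid angle and the construction of the labels. Section \ref{se:impulses} contains the counting argument and the proofs of Theorem \ref{th:cone} and Corollary \ref{co:pinned}. Theorem \ref{th:upper} is proved in Section \ref{se:number}. The proof of Theorem \ref{th:lower}, in Section \ref{se:example}, does not use Sections \ref{se:angles}--\ref{se:number}.

\section{Assumptions and notation}\label{se:notation}

The $i$-th ball has mass $m_i$, radius $r_i$, center $x^i(t)$ and velocity $v^i(t)$. We use the coordinates
\[
\bx=(\sqrt{m_1}\,x^1,\dots,\sqrt{m_n}\,x^n),\qquad
\bv=(\sqrt{m_1}\,v^1,\dots,\sqrt{m_n}\,v^n)
\]
in $\R^{nd}$, and work under the following assumptions.

(A1) Units are chosen so that $1\le m_i\le\mu$ and $1/2\le r_i\le\rho/2$. Identical balls have mass $1$ and diameter $1$.

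(A2) The evolution is defined on an open time interval, collision times do not accumulate in this interval, and no ball collides with two others at once. Our bounds do not depend on the interval, so we may shrink it and suppose that there are finitely many collisions. If disjoint pairs collide at the same instant, we count these collisions separately and treat them as consecutive, in any order.

(A3) The center of mass rests at the origin. This is achieved by a change of the inertial frame.

(A4) We have $|\bv|=1$. This is achieved by rescaling time, unless $\bv=0$, in which case there are no collisions.

\medskip
For a pair $e=\{i,j\}$, the function
\[
\phi_e(\bx)=(1/m_i+1/m_j)^{-1/2}\,|x^i-x^j|
\]
is convex and homogeneous of degree one. Its gradient $\nu_e(\bx)$ is a unit vector. Indeed, if $\omega=(x^i-x^j)/|x^i-x^j|$, then the only non-zero blocks of $\nu_e(\bx)$ are $\omega\sqrt{m_j/(m_i+m_j)}$ in position $i$ and $-\omega\sqrt{m_i/(m_i+m_j)}$ in position $j$. The map $z\mapsto z/|z|$ is $1$-Lipschitz on $\{|z|\ge1\}$. Hence, for configurations $\bx$ and $\by$ of non-overlapping balls,
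\begin{align}\label{eq:nu}
\nu_e(\bx)\cdot\bx=\phi_e(\bx)\ge 1/\sqrt2,\qquad
|\nu_e(\bx)-\nu_e(\by)|\le\sqrt2\,|\bx-\by|.
\end{align}

Let $t_k$ be the time of the $k$-th collision and let $e_k$ be the pair involved. This collision reflects $\bv$ in the hyperplane orthogonal to $\nu=\nu_{e_k}(\bx(t_k))$. In other words, it adds $a_k\nu$ to $\bv$ for some $a_k>0$, and $\nu\cdot\bv$ changes from $-a_k/2$ to $a_k/2$. We call $a_k$ the \emph{impulse} of the collision.

\begin{lemma}\label{le:return}
If $k<l$ and $e_k=e_l=e$, then
\begin{align}\label{eq:return}
\frac{a_k+a_l}{2}+\sum_{k<p<l}a_p\;\nu_e(\bx(t_p))\cdot\nu_{e_p}(\bx(t_p))\le0 .
\end{align}
\end{lemma}

\begin{proof}
The quantity $\nu_e(\bx)\cdot\bv$ equals $a_k/2$ just after the $k$-th collision and $-a_l/2$ just before the $l$-th one. The sum in \eqref{eq:return} is the sum of its jumps in between. During free flight it is the derivative of the convex function $\phi_e$ along a line, so it does not decrease.
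\end{proof}

\section{Solid angles and controlling sets}\label{se:angles}

For a convex set $Q$ with $\gamma(Q)>0$, let $b(Q)=\gamma(Q)^{-1}\int_Q y\,d\gamma(y)$ be its Gaussian barycenter. Differentiation under the integral sign gives
\begin{align}\label{eq:grad}
\nabla_z\log\gamma(Q-z)\big|_{z=0}=b(Q).
\end{align}
With $b=b(Q)$, Jensen's inequality gives
\[
\gamma(Q)\exp(|b|^2)\le\int_Q \exp(b\cdot y)\,d\gamma(y)\le\exp(|b|^2/2),
\]
and therefore
\begin{align}\label{eq:bary}
|b(Q)|^2\le2\log(1/\gamma(Q)).
\end{align}

We need two classical facts. By Pr\'ekopa's theorem \cite{Pre73}, the function $z\mapsto\log\gamma(Q-z)$ is concave. By Gr\"unbaum's inequality \cite{Gru60}, in the form given in \cite[Section 5]{LV07}, a half-space containing the barycenter of a log-concave probability density has probability at least $\exp(-1)>1/3$.

The first step of the next proof uses the familiar monotonicity of an optimal matching, from the theory of optimal transport.

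\begin{lemma}\label{le:angle}
For every configuration $\bx$ of $n$ balls satisfying {\rm(A1)},
\[
\gamma\bigl(\{\by\in\R^{nd}:\nu_e(\bx)\cdot\by\ge0\text{ for all pairs } e\}\bigr)\ge (n!)^{-\mu}.
\]
\end{lemma}

\begin{proof}
Consider the convex cone
\[
\calM=\{(v^1,\dots,v^n):(x^i-x^j)\cdot(v^i-v^j)\ge0\text{ for all } i,j\}.
\]

\emph{Step 1}. Given any $v^1,\dots,v^n\in\R^d$, choose a permutation $\sigma$ that maximizes $\sum_i x^i\cdot v^{\sigma(i)}$. Exchanging $\sigma(i)$ and $\sigma(j)$ cannot increase the sum, which means that $(v^{\sigma(1)},\dots,v^{\sigma(n)})\in\calM$. Thus $n!$ isometric copies of $\calM$ cover $\R^{nd}$, and $\gamma(\calM)\ge1/n!$. This proves the lemma for equal masses.

\medskip
\emph{Step 2}. For $s\in[0,1]$, let $\Sigma_s$ be the diagonal matrix whose $i$-th block is $m_i^{-s}$ times the identity, and put $h(s)=-\log\gamma(\Sigma_s^{-1/2}\calM)$. The cone in the statement is $\Sigma_1^{-1/2}\calM$, so it is enough to show that $h(1)\le\mu h(0)$.

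Let $s<t$ and $Q=\Sigma_t^{-1/2}\calM$. Let $U$ be a centered Gaussian vector with covariance $\Sigma_s\Sigma_t^{-1}-I$. This matrix lies between $0$ and $(\mu^{t-s}-1)I$. By Pr\'ekopa's theorem, \eqref{eq:grad} and \eqref{eq:bary},
\[
\exp(-h(s))=\mathbb E\,\gamma(Q-U)\le\gamma(Q)\,\mathbb E\exp(b(Q)\cdot U)
\le\exp\bigl(-h(t)+(\mu^{t-s}-1)h(t)\bigr).
\]
So $h(s)\ge(2-\mu^{t-s})h(t)$. For large $k$, iteration gives $h(0)\ge(2-\mu^{1/k})^k h(1)$, and the factor $(2-\mu^{1/k})^k$ tends to $1/\mu$.
\end{proof}

From now until the end of Section \ref{se:impulses}, we consider arbitrary unit vectors $(\nu_e)_{e\in E}$ satisfying \eqref{eq:cone}, and use the notation \eqref{eq:H}. Note that $\theta\le\kappa^2\le1$.

\begin{definition}
A non-empty set $B\subset E$ \emph{controls} a set $S\subset E$ if some convex combination $\xi$ of the vectors $\nu_e$, $e\in B$, satisfies $\xi\cdot\nu_f\ge\theta$ for all $f\in S$.
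\end{definition}

The point of the next lemma is that a single small set serves a whole increasing chain. Its proof is a Gaussian version of the center of gravity method of Levin \cite{Lev65} and Newman \cite{New65}.

\begin{lemma}\label{le:control}
Let $S_1\subset S_2\subset\dots\subset S_q$ be non-empty subsets of $E$. There is a set $B\subset E$ with $|B|\le3H$ such that $B\cap S_j$ controls $S_j$ for every $j$.
\end{lemma}

\begin{proof}
\emph{Step 1}. For $B\subset E$, let $Q_B=\{y:\nu_e\cdot y\ge\kappa\text{ for all }e\in B\}$. This set contains $\calC+w$. We have $\gamma(\calC+w)=\int_\calC\exp(-w\cdot y-1/2)\,d\gamma(y)$, so the Cauchy--Schwarz inequality yields
\[
\alpha^2\le\gamma(\calC+w)\int\exp(w\cdot y+1/2)\,d\gamma(y)=\gamma(\calC+w)\exp(1).
\]
Hence, for every $B$,
\begin{align}\label{eq:QB}
\gamma(Q_B)\ge\exp(-H).
\end{align}

If $\nu_e\cdot z\ge0$ for all $e\in B$, then $Q_B-sz\supset Q_B$ for $s\ge0$, and \eqref{eq:grad} gives $b(Q_B)\cdot z\ge0$. By Farkas' lemma, $b(Q_B)=\sum_{e\in B}\lambda_e\nu_e$ for some $\lambda_e\ge0$. By \eqref{eq:bary} and \eqref{eq:QB},
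\begin{align}\label{eq:lambda}
\kappa\sum_{e\in B}\lambda_e\le b(Q_B)\cdot w\le\sqrt{2H}.
\end{align}

\medskip
\emph{Step 2}. We start with $B=\emptyset$ and proceed in stages $j=1,\dots,q$. In stage $j$, as long as there is an $f\in S_j$ with $b(Q_B)\cdot\nu_f<\kappa$, we add one such $f$ to $B$ and recompute the barycenter.

Adding $f$ removes from $Q_B$ the half-space $\{y:\nu_f\cdot y<\kappa\}$, which contains $b(Q_B)$. By Gr\"unbaum's inequality, $\gamma(Q_B)$ is multiplied by at most $2/3$. In view of \eqref{eq:QB}, the total number of additions in all stages is at most $H/\log(3/2)\le3H$.

Let $B_j$ be the set obtained at the end of stage $j$. Then $B_j\subset S_j$, and $b(Q_{B_j})\cdot\nu_f\ge\kappa$ for all $f\in S_j$. In particular $b(Q_{B_j})\ne0$. Dividing this vector by the sum of its coefficients $\lambda_e$ and using \eqref{eq:lambda}, we see that $B_j$ controls $S_j$. Since $B_j\subset B_q\cap S_j$, the set $B=B_q$ has the required properties.
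\end{proof}

\section{Sequences of impulses}\label{se:impulses}

The following definition retains only inequality \eqref{eq:return}, with fixed normals and some room for error.

\begin{definition}
A sequence $(e_k,a_k)_{1\le k\le N}$, with $e_k\in E$ and $a_k>0$, is \emph{admissible} if
\begin{align}\label{eq:adm}
\frac{a_k+a_l}{2}+\sum_{k<p<l}a_p\left(\nu_e\cdot\nu_{e_p}-\frac\theta4\right)\le0
\end{align}
whenever $k<l$ and $e_k=e_l=e$.
\end{definition}

The reversal of an admissible sequence is admissible. We will repeatedly use the fact that the expression in parentheses in \eqref{eq:adm} is at least $-2$.

Fix an admissible sequence. A \emph{block} is a set of consecutive indices, possibly empty. For a block $P$, let
\[
S(P)=\{e_k:k\in P\},\qquad a(P)=\sum_{k\in P}a_k .
\]
Blocks are called \emph{consecutive} if each begins immediately after the previous one ends. The first lemma is proved in the same way as the classical convergence theorem for the perceptron.

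\begin{lemma}\label{le:energy}
If $P,Q$ are consecutive blocks and $S(Q)\subset S(P)$, then $a(Q)\le8\kappa^{-2}a(P)$.
\end{lemma}

\begin{proof}
Let $y_l=\sum_{p\in Q,\,p\le l}a_p\nu_{e_p}$. For $l\in Q$, apply \eqref{eq:adm} with an index $k\in P$ such that $e_k=e_l$. This gives
\[
\frac{a_l}2+\nu_{e_l}\cdot y_{l-1}\le2a(P)+\frac\theta4\,a(Q).
\]
The left hand side, multiplied by $2a_l$, equals $|y_l|^2-|y_{l-1}|^2$. We sum over $l\in Q$ and write $y=\sum_{p\in Q}a_p\nu_{e_p}$. Since $|y|\ge y\cdot w\ge\kappa a(Q)$, we obtain
\[
\kappa^2a(Q)^2\le|y|^2\le4a(P)a(Q)+\frac\theta2\,a(Q)^2 .
\]
The lemma follows because $\theta\le\kappa^2$.
\end{proof}

\begin{lemma}\label{le:between}
Let $P,Q,P'$ be consecutive blocks. If a set $B\subset S(P)\cap S(P')$ controls $S(Q)$, then $a(Q)\le4\theta^{-1}(a(P)+a(P'))$.
\end{lemma}

\begin{proof}
For $e\in B$, apply \eqref{eq:adm} with $k\in P$ and $l\in P'$ such that $e_k=e_l=e$. We get
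\[
\sum_{p\in Q}a_p\left(\nu_e\cdot\nu_{e_p}-\frac\theta4\right)\le2(a(P)+a(P')).
\]
By taking a convex combination over $e\in B$, we may replace $\nu_e$ with a vector $\xi$ such that $\xi\cdot\nu_{e_p}\ge\theta$ for all $p\in Q$. The left hand side is then at least $\frac34\theta a(Q)$.
\end{proof}

\begin{lemma}\label{le:rounds}
Let $P_1,\dots,P_q$ be consecutive blocks. Suppose that $B$ controls $S(P_1\cup\dots\cup P_q)$ and that $B\subset S(P_i)$ for every $i$. Then
\[
q\le M:=\frac{162\,\ell}{\theta\kappa^2}.
\]
\end{lemma}

\begin{proof}
Choose $j$ so that $a(P_j)$ is minimal. For $i\ge j$, let $R_i=P_j\cup\dots\cup P_i$. For $i>j$, Lemma \ref{le:between}, applied to $P_j$, $P_i$ and the block between them, gives
\begin{align}\label{eq:growth}
a(R_i)\le(1+4/\theta)\bigl(a(P_j)+a(P_i)\bigr)\le10\,a(P_i)/\theta .
\end{align}
Suppose that $j\le i<i'$ and $S(R_i)=S(R_{i'})$. By \eqref{eq:growth} and Lemma \ref{le:energy},
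\[
(i'-i)\frac{\theta}{10}\,a(R_i)\le a(P_{i+1}\cup\dots\cup P_{i'})\le\frac8{\kappa^2}\,a(R_i).
\]
So $i'-i\le80/(\theta\kappa^2)$. The sets $S(R_i)$ are non-empty and nested, so they take at most $\ell$ values. Each value is taken at most $81/(\theta\kappa^2)$ times. Hence there are at most $M/2$ indices $i\ge j$. By reversal, there are at most $M/2$ indices $i\le j$.
\end{proof}

We now come to the main counting estimate. Removing one wall at a time is the scheme of \cite{BFK98}. The new feature is that only the walls in a label have to be removed.

\begin{theorem}\label{th:adm}
Every admissible sequence has length $N\le N_*$.
\end{theorem}

\begin{proof}
\emph{Step 1}. For each index $k$, apply Lemma \ref{le:control} to the chain
\[
\{e_k\}\subset\{e_k,e_{k+1}\}\subset\dots\subset\{e_k,\dots,e_N\}.
\]
We obtain a set $B(k)\subset E$ with at most $3H$ elements, which we call the \emph{label} of $k$. For every block $P$ whose first index is $k$, the set $B(k)\cap S(P)$ controls $S(P)$.

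\medskip
\emph{Step 2}. Fix $B\subset E$. We claim that a block $P$ with $|B\cap S(P)|\le s$ contains at most $(M+1)^s-1$ indices with label $B$. The proof is by induction on $s\geq 0$.

We may assume that $P$ contains an index with label $B$. After deleting an initial part of $P$, we may assume that it begins with one. Then $B'=B\cap S(P)$ controls $S(P)$. In particular $B'\ne\emptyset$, which settles the case $s=0$.

Let $s\ge1$. Let $P_1$ be the shortest initial part of $P$ with $B'\subset S(P_1)$. Define $P_2$ in the same way within $P\setminus P_1$, and continue for as long as possible. We obtain consecutive blocks $P_1,\dots,P_q$ and a remainder in which some element of $B'$ does not occur. By Lemma \ref{le:rounds}, $q\le M$.

Delete the last index of each $P_i$. What is left of $P$ consists of $q+1$ blocks, possibly empty. Each of them misses an element of $B'$, so at most $s-1$ elements of $B$ occur in it. By the induction hypothesis, the number of indices in $P$ with label $B$ is at most
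\[
q+(q+1)\bigl((M+1)^{s-1}-1\bigr)\le(M+1)^s-1 .
\]
This proves the claim.

\medskip
\emph{Step 3}. We apply the claim with $P=\{1,\dots,N\}$ and sum over all possible labels:
\[
N\le\sum_{B\subset E,\ |B|\le3H}(M+1)^{|B|}
\le\sum_{0\le s\le3H}\bigl(\ell(M+1)\bigr)^s
\le\bigl(1+\ell(M+1)\bigr)^{3H}\le N_*.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cone}]
Suppose that the $k$-th folding adds $a_k\nu_{e_k}$ to the vector $v$. Then $a_k>0$, and $\nu_{e_k}\cdot v$ changes from $-a_k/2$ to $a_k/2$. If $k<l$ and $e_k=e_l=e$, it follows that
\[
\frac{a_k+a_l}2+\sum_{k<p<l}a_p\,\nu_e\cdot\nu_{e_p}=0.
\]
So the sequence is admissible and Theorem \ref{th:adm} applies. Each reflection of a billiard trajectory in $\calC$ is a folding of its velocity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:pinned}]
The contact graph has at most $n$ components, and they do not interact. So we may assume that it is connected. Put the center of mass at the origin. Then $|x^i|\le n$ for all $i$, so $|\bx|\le n^{3/2}$. Collisions are foldings of $\bv$ with respect to the vectors $\nu_e(\bx)$. By \eqref{eq:nu} and Lemma \ref{le:angle}, condition \eqref{eq:cone} holds with $\ell=\binom n2$, $w=\bx/|\bx|$, $\kappa=1/(2n^{3/2})$ and $\alpha=1/n!$. Now apply Theorem \ref{th:cone}.
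\end{proof}

\section{Number of collisions}\label{se:number}

We return to moving balls, under (A1)--(A4). For $n\ge2$, put
\[
\eta=\mu^{-1/2}n^{-3/2},\qquad L=\frac{2\rho}\eta,\qquad
\kappa=\frac1{2L},\qquad \ell=\binom n2,\qquad \alpha=(n!)^{-\mu},
\]
and define $H$, $\theta$ and $N_*$ by \eqref{eq:H}. Then $H\le2\mu n\log n$.

\begin{lemma}\label{le:window}
Let $I$ be a time interval of length at most $\theta/12$, and suppose that $|\bx(s)|\le L$ for some $s\in I$. Then there are at most $N_*$ collisions in $I$.
\end{lemma}

\begin{proof}
Put $\nu_e=\nu_e(\bx(s))$ for all pairs $e$, and $w=\bx(s)/|\bx(s)|$. Condition \eqref{eq:cone} holds by \eqref{eq:nu} and Lemma \ref{le:angle}. For $t\in I$ we have $|\bx(t)-\bx(s)|\le\theta/12$, so \eqref{eq:nu} gives
\[
\nu_e(\bx(t))\cdot\nu_f(\bx(t))\ge\nu_e\cdot\nu_f-2\sqrt2\,\theta/12\ge\nu_e\cdot\nu_f-\theta/4 .
\]
By Lemma \ref{le:return}, the collisions in $I$ form an admissible sequence. The bound follows from Theorem \ref{th:adm}.
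\end{proof}

The passage from short intervals to the whole evolution follows the splitting idea of \cite{BD18} and \cite{Bur21}. The monotonicity properties used in the next proof go back to \cite{Vas79,Ill89}; see also \cite[Section 4]{BD18}.

\begin{lemma}\label{le:virial}
The set $\{t:|\bx(t)|\le L\}$ is an interval of length at most $2L$, possibly empty. The curve $t\mapsto\bx(t)/|\bx(t)|$ has length at most $\pi$.
\end{lemma}

\begin{proof}
The function $\bx\cdot\bv$ has derivative $1$ during free flight, and its jumps are positive by \eqref{eq:nu}. So $|\bx(t)|^2-t^2$ is convex, and the set in question is an interval. If $s$ and $t$ belong to it, then $0\le|\bx((s+t)/2)|^2\le L^2-(t-s)^2/4$.

The angle between $\bx$ and $\bv$ takes values in $[0,\pi]$ and decreases at collisions. During a free flight it decreases by exactly the length of the arc traced by $\bx/|\bx|$. This proves the second statement.
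\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Let $K_n$ be the supremum of the number of collisions over all dimensions and all families of at most $n$ balls satisfying (A1) and (A2). Then $K_1=0$. Consider a family of $n\ge2$ balls, normalized as in (A3) and (A4).

\medskip
\emph{Step 1}. By Lemmas \ref{le:window} and \ref{le:virial}, at most $(24L/\theta+1)N_*\le25LN_*/\theta$ collisions occur while $|\bx|\le L$.

\medskip
\emph{Step 2}. The remaining times form at most two intervals. By Lemma \ref{le:virial}, we can divide these into at most $4\pi/\eta+2\le15/\eta$ intervals, on each of which $\bx/|\bx|$ travels a distance of at most $\eta/4$. Let $I$ be one of them, fix $s\in I$, and write $z^i(t)=x^i(t)/|\bx(t)|$.

Since $\sum_im_i|z^i(s)|^2=1$, one of the points $z^i(s)$ has norm at least $(\mu n)^{-1/2}=n\eta$. The origin lies in the convex hull of these points, so their diameter is at least $n\eta$. Therefore the graph that joins $i$ and $j$ when $|z^i(s)-z^j(s)|<\eta$ is disconnected. Split the balls into two non-empty groups with no edge between them. Each $z^i$ moves by at most $\eta/4$ during $I$. So, for $t\in I$ and for $i,j$ in different groups,
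\[
|x^i(t)-x^j(t)|\ge|\bx(t)|\,\eta/2>L\eta/2=\rho\ge r_i+r_j .
\]
The two groups do not interact during $I$, and so $I$ contains at most $2K_{n-1}$ collisions.

\medskip
\emph{Step 3}. We have proved that
\[
K_n\le\frac{30}\eta\,K_{n-1}+\frac{25LN_*}\theta .
\]
The quantities $1/\eta$ and $LN_*/\theta$ increase with $n$, so $K_n\le n(30/\eta)^n\cdot25LN_*/\theta$. Each of the numbers $\ell$, $L$, $1/\eta$, $1/\kappa$ and $1/\theta$ is bounded by an absolute power of $n\mu\rho$. The exponent $3H$ in the definition of $N_*$ is at most $6\mu n\log n$. The theorem follows.
\end{proof}

\section{Configurations with many collisions}\label{se:example}

In this section all balls have mass $1$ and diameter $1$. A \emph{contact} of a configuration $\bx$ is a pair of touching balls. The \emph{Gram matrix} of $\bx$ is the matrix $G_{ef}=\nu_e(\bx)\cdot\nu_f(\bx)$, indexed by the contacts. We have $G_{ee}=1$, and $G_{ef}=0$ if $e$ and $f$ are disjoint. If $e\ne f$ share a ball, and $s,s'$ are the unit vectors from its center to the other two centers, then
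\begin{align}\label{eq:gram}
G_{ef}=\tfrac12\,s\cdot s',\qquad |s-s'|^2=2-4G_{ef}.
\end{align}

We use the following formalism from \cite{BI21}. Let $A$ be an $\ell\times\ell$ matrix with ones on the diagonal. An \emph{$A$-trajectory} is a continuous piecewise linear map $f$ from an interval to $[0,\infty)^\ell$, with finitely many break points and with the following properties. No two coordinates vanish at the same time, and none vanishes at an endpoint. The map is linear wherever all coordinates are positive. If $f_i(t)=0$, then $t$ is called a collision, and
\[
f_j'(t+)=f_j'(t-)-2A_{ij}f_i'(t-),\qquad j=1,\dots,\ell .
\]

\begin{lemma}[{\cite[Lemmas 3.3, 3.4 and 2.2]{BI21}}]\label{le:bi}
Suppose that $A$ admits a trajectory with $N$ collisions.

{\rm(i)} So does every sufficiently close matrix with ones on the diagonal.

{\rm(ii)} So does the matrix $(\lambda_jA_{ij}/\lambda_i)$, for any $\lambda_1,\dots,\lambda_\ell>0$.

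{\rm(iii)} If $A$ is invertible and is the Gram matrix of a configuration of $n$ balls in $\R^d$, then $K(n,d)\ge N$.
\end{lemma}

In (iii), an $A$-trajectory is a billiard trajectory in the tangent cone to the configuration space, described by its distances to the faces. The corresponding motion of balls is obtained on a bounded time interval. As noted in \cite{BI21}, a small perturbation extends it to all times without losing collisions.

The contact graphs in \cite{BI21} are trees. We need many more contacts than balls, while keeping exact control of the whole Gram matrix.

\subsection{A lattice packing}\label{ss:packing}

Fix an odd integer $D\ge3$ and an integer $k\ge D$. Let $Y$ and $Z$ be the sets of points of $\Z^D$ with non-negative coordinates whose sum is $k$ and $k+1$, respectively. Then
\begin{align}\label{eq:T}
T:=|Y|=\binom{k+D-1}{D-1},\qquad |Z|=\frac{k+D}{k+1}\,T\le2T .
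\end{align}
Let $\be_1,\dots,\be_D$ be the standard basis of $\R^D$. The ball centered at $y\in Y$ touches the balls centered at $y+\be_1,\dots,y+\be_D\in Z$. We call these $D$ contacts, in this order, the \emph{star} of $y$. There are no other contacts within $Y\cup Z$.

The set $Y$ can be listed as $y^1=k\be_1,y^2,\dots,y^T=k\be_D$ so that each difference $y^{t+1}-y^t$ has the form $\be_i-\be_j$. This standard Gray code exists for all $D\ge1$ and $k\ge0$, by induction on $D$. Namely, for $s=0,\dots,k$, run through the points with last coordinate $s$ using the list for $(D-1,k-s)$, forward if $s$ is even and backward if $s$ is odd.

Give $y\in Y$ the color $\chi(y)=\sum_i iy_i \bmod D$. The neighbors in $Y$ of any fixed $z\in Z$ have distinct colors. In particular, $\chi(y^t)\ne\chi(y^{t+1})$. Extend $\R^D$ to $\R^D\times\R^{2D}$ by adding two orthonormal basis vectors $p_a,q_a$ for each color $a$.

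For $1\le t<T$, write $y^{t+1}-y^t=\be_i-\be_j$, and put $q=q_{\chi(y^t)}$ and $p=p_{\chi(y^{t+1})}$. Join $y^t$ to $y^{t+1}$ by the lattice path with steps
\begin{align}\label{eq:steps}
(s_1,\dots,s_6)=(q,\ p,\ \be_i,\ -\be_j,\ -q,\ -p),
\end{align}
and place a ball at each of its five interior vertices. We call the six contacts along this path the $t$-th \emph{connector}. By \eqref{eq:T}, there are now at most $8T$ balls.

\begin{lemma}\label{le:contacts}
All centers are distinct. The only contacts are those in the stars and the connectors, and all other distances between centers are at least $\sqrt2$.
\end{lemma}

\begin{proof}
Call the components of a center in $\R^D$ and $\R^{2D}$ its base and its height. Over a base $y\in Y$ of color $a$, the heights are $0$, the heights $q_a$ and $q_a+p_{a'}$ from the outgoing connector, and the heights $p_a$ and $p_a+q_{a''}$ from the incoming one, if these connectors exist. Here $a',a''\ne a$. So these heights are distinct, and only consecutive vertices of a connector are at distance $1$.

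Over a base $z\in Z$, every non-zero height has the form $q_a+p_{a'}$. The pair $(z,a)$ determines the starting point of the connector. So these heights are distinct. No two heights over $z$ are at distance $1$, because all have even coordinate sums.

Two lattice points at distance $1$ have the same base or the same height, so it remains to consider centers with a common non-zero height. At heights $p_a$ and $q_a$, all bases lie in $Y$, and there are no contacts. At height $q_a+p_{a'}$, every base in $Y$ has color $a$ or $a'$. A base $z\in Z$ at this height has only one neighbor of each of these colors, and they are the ends of its own connector. The last statement of the lemma holds because squared distances are integers.
\end{proof}

Number the contacts $1,\dots,\ell$ in the following order: the star of $y^1$, the first connector, the star of $y^2$, the second connector, and so on, ending with the star of $y^T$. For every $j\ge2$, we call $j-1$ a \emph{parent} of $j$. If $j$ occupies one of the positions $3,5,\dots,D$ in a star, we also call $j-2$ a parent of $j$. A contact shares a ball with each of its parents. The number of contacts with two parents is
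\[
g=T(D-1)/2 .
\]

For $\eps>0$, let $G^\eps$ be the symmetric matrix with ones on the diagonal, with $G^\eps_{ij}=G^\eps_{ji}=-\eps^{j-i}$ when $i$ is a parent of $j$, and with all other entries equal to zero.

\subsection{Adjusting the angles}

\begin{lemma}\label{le:realize}
For all sufficiently small $\eps>0$, the matrix $G^\eps$ is the Gram matrix of a configuration of at most $8T$ balls in $\R^{10D}$.
\end{lemma}

\begin{proof}
We regard the packing of Section \ref{ss:packing} as a subset of $\R^{10D}$ and deform it. Each center will move by $o(1)$ as $\eps\to0$, with $D$ and $k$ fixed. By Lemma \ref{le:contacts}, no overlaps or new contacts can appear. We only have to preserve the existing contacts and arrange the angles prescribed by \eqref{eq:gram}.

\medskip
\emph{Step 1}. We begin with the stars. For $1\le i<j\le D$, let
\[
w_{ij}=w_{ji}=\begin{cases}4\eps&\text{if } j=i+1,\\ 4\eps^2&\text{if $j=i+2$ and $j$ is odd},\\0&\text{otherwise.}\end{cases}
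\]
Put $W=16\eps$, $w_i=W-\sum_{j\ne i}w_{ij}\ge0$, and $\zeta=\exp(\pi\sqrt{-1}/3)$. Note that $|1-\zeta|^2=1$ and $|1-\zeta^2|^2=3$. Let $\Lambda$ be the linear map of $\R^D$ that multiplies vectors with coordinate sum zero by $\sqrt{1-W}$, and multiplies $(1,\dots,1)$ by a number $h>0$ chosen below. We move $y\in Y$ and $z\in Z$ to the points
\begin{align*}
F(y)&=\Bigl(\Lambda y,\ \bigl(\sqrt W\,\zeta^{y_i}\bigr)_{i},\ 0,\ 0\Bigr),\\
F(z)&=\Bigl(\Lambda z,\ 0,\ \bigl(\sqrt{w_i}\,\zeta^{z_i}\bigr)_{i},\ \bigl(\sqrt{w_{ij}}\,\zeta^{z_i-z_j}\bigr)_{i<j,\,w_{ij}>0}\Bigr).
\end{align*}
Their heights remain zero and are not displayed. There are at most $D+D+3D/2$ complex coordinates, so they fit into the $7D$ real dimensions not used so far.

For all $y\in Y$ and all $l$,
\[
|F(y+\be_l)-F(y)|^2=(1-W)\Bigl(1-\frac1D\Bigr)+\frac{h^2}D+DW+\sum_iw_i+\sum_{i<j}w_{ij}.
\]
We choose $h$ so that the right hand side equals $1$. Then $h=1+o(1)$, so each point moves by $o(1)$.

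If $y,y'\in Y$ and $y-y'=\be_i-\be_j$ with $i\ne j$, then
\[
|F(y)-F(y')|^2=2(1-W)+2W=2 .
\]
By \eqref{eq:gram}, the Gram entry of two contacts that meet at a point of $Z$ is zero. This agrees with $G^\eps$, since such contacts belong to different stars.

Next, let $z,z'\in Z$ and $z-z'=\be_i-\be_j$ with $i\ne j$. The exponent of $\zeta$ in the coordinate indexed by $\{i,j\}$ changes by $\pm2$. In every other coordinate whose index contains $i$ or $j$, it changes by $\pm1$. Thus
\[
|F(z)-F(z')|^2=2(1-W)+w_i+w_j+\sum_{l\ne i,j}(w_{il}+w_{jl})+3w_{ij}=2+w_{ij}.
\]
So the Gram entry of the $i$-th and $j$-th contacts of any star is $-w_{ij}/4$, as required.

\medskip
\emph{Step 2}. We now choose the first and last steps of the connectors. At a point $y\in Y$ of color $a$, the original contact directions are among the orthonormal vectors $\be_1,\dots,\be_D,q_a,p_a$. The first $D$ of them have changed by $o(1)$. We replace $q_a$ with a unit vector that has the required inner products with these $D$ vectors. The inner products are $O(\eps)$ and determine its component in their span. We take the orthogonal component parallel to that of $q_a$, so that the new vector is $q_a+o(1)$. In the same way we replace $p_a$ with a unit vector $p_a+o(1)$ that has the required inner products with all the preceding ones.

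\medskip
\emph{Step 3}. In the $t$-th connector, $s_1$ and $s_6$ are now fixed. It remains to find $s_2,\dots,s_5\in\R^{10D}$ such that
\begin{gather*}
|s_l|^2=1\quad(2\le l\le5),\qquad s_l\cdot s_{l+1}=2\eps\quad(1\le l\le5),\\
s_1+\dots+s_6=F(y^{t+1})-F(y^t).
\end{gather*}
The data of this system converge as $\eps\to0$, and \eqref{eq:steps} solves the limiting system. By the implicit function theorem, it is enough to check that the differentials of these equations with respect to $(s_2,\dots,s_5)$ are linearly independent at \eqref{eq:steps}.

A linear relation among them amounts to numbers $\alpha_l,\beta_l$ and a vector $u$ such that
\[
\beta_{l-1}s_{l-1}+\alpha_ls_l+\beta_ls_{l+1}=u,\qquad l=2,\dots,5.
\]
Then $u$ lies in the span of each of the triples
\[
\{q,p,\be_i\},\quad\{p,\be_i,\be_j\},\quad\{\be_i,\be_j,q\},\quad\{\be_j,q,p\}.
\]
The vectors $q,p,\be_i,\be_j$ are orthonormal, so $u=0$. Each triple is linearly independent, so all $\alpha_l$ and $\beta_l$ vanish too. This completes the proof.
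\end{proof}

\subsection{Doubling the number of collisions}

Let $A$ be the $\ell\times\ell$ matrix with ones on the diagonal, with $A_{ij}=-1$ when $i$ is a parent of $j$, and with all other entries equal to zero. The next lemma adapts the doubling mechanism of \cite{BI21} to our pattern of parents.

\begin{lemma}\label{le:model}
There is an $A$-trajectory with at least $2^{g-2}$ collisions.
\end{lemma}

\begin{proof}
\emph{Step 1}. We define two-sided arithmetic progressions $X_1,\dots,X_\ell$ of dyadic rationals. Let $X_1=\frac12+\Z$. For $j\ge2$, let $X_j'$ be the union of the sets $X_i$ over the parents $i$ of $j$, and let $X_j$ consist of the midpoints between consecutive points of $X_j'$.

If $j$ has one parent, then $X_j$ has the same spacing as $X_{j-1}$. If $j$ has two parents, then $j-2$ is the only parent of $j-1$. In that case $X_j'$ is the disjoint union of $X_{j-2}$ and its midpoints, so $X_j$ is a progression with half the spacing of $X_{j-1}$. It follows that $X_\ell$ has spacing $2^{-g}$.

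Put $f_j(t)=\dist(t,X_j)$ for $t\in[1/3,2/3]$. The endpoints are not dyadic, so they are not break points. The slope of $f_j$ changes from $-1$ to $1$ at the zeros of $f_j$. It changes from $1$ to $-1$ at the zeros of $f_i$, for each parent $i$ of $j$, and it has no other jumps. These are the jumps required of an $A$-trajectory. The function $f_\ell$ has at least $\lfloor2^g/3\rfloor\ge2^{g-2}$ zeros.

\medskip
\emph{Step 2}. It remains to separate the zeros of different coordinates. Add a small number $\delta_j$ to $f_j(1/3)$, keep the initial slopes, and let the slopes switch by the rules of Step 1. By induction on $j$, the zeros of $f_j$ move only slightly, so they still alternate with the zeros of the parent coordinates.

The first zero of $f_j$, if there is one, is either $1/3+f_j(1/3)$ or $2\tau-1/3+f_j(1/3)$, where $\tau$ is a zero of a parent coordinate. Each later zero is the reflection of the preceding one about a zero of a parent coordinate. Hence every zero of $f_j$ is an affine function of $\delta_1,\dots,\delta_j$ in which $\delta_j$ has coefficient $\pm1$. If $(\delta_1,\dots,\delta_\ell)$ avoids finitely many hyperplanes, no two coordinates vanish together, and we obtain an $A$-trajectory.
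\end{proof}

\begin{theorem}\label{th:example}
If $D\ge3$ is odd, $k\ge D$ and $T=\binom{k+D-1}{D-1}$, then
\[
K(8T,10D)\ge2^{T(D-1)/2-2}.
\]
\end{theorem}

\begin{proof}
Let $A^\eps_{ij}=\eps^{i-j}G^\eps_{ij}$. If $i$ is a parent of $j$, then $A^\eps_{ij}=-1$ and $A^\eps_{ji}=-\eps^{2(j-i)}$. So $A^\eps\to A$ as $\eps\to0$. By Lemma \ref{le:model} and Lemma \ref{le:bi}(i), for small $\eps$ there is an $A^\eps$-trajectory with at least $2^{g-2}$ collisions. By Lemma \ref{le:bi}(ii) with $\lambda_j=\eps^j$, the same is true of $G^\eps$. This matrix is close to the identity, so it is invertible. Lemma \ref{le:realize} and Lemma \ref{le:bi}(iii) give a family of at most $8T$ balls in $\R^{10D}$ with at least $2^{g-2}$ collisions. Finally, $K(n,d)$ is non-decreasing in $n$, since distant balls can be added.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
The function $K(n,d)$ is also non-decreasing in $d$. If $d<30$ or $n<512$, then $\min(d,\log n)\le30$ and the theorem follows from \eqref{eq:bi}.

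Otherwise, let $D$ be the largest odd integer with $10D\le d$ and $8\cdot4^D\le n$. Then $D\ge3$ and $D-1\ge c\min(d,\log n)$. The numbers $T_k=\binom{k+D-1}{D-1}$ satisfy $T_D\le4^D$ and $T_k<T_{k+1}\le2T_k$ for $k\ge D$. So we can choose $k\ge D$ with $n/16<T_k\le n/8$. By Theorem \ref{th:example},
\[
K(n,d)\ge2^{n(D-1)/32-2}\ge2^{n(D-1)/64}.\qedhere
\]
\end{proof}

\begin{thebibliography}{ABD18}

\bibitem[ABD18]{ABD18}
J.~S. Athreya, K.~Burdzy and M.~Duarte, On pinned billiard balls and foldings, arXiv:1807.08320.

\bibitem[BD18]{BD18}
K.~Burdzy and M.~Duarte, On the number of hard ball collisions, arXiv:1804.04650.

\bibitem[BD19]{BD19}
K.~Burdzy and M.~Duarte, A lower bound for the number of elastic collisions, \emph{Comm. Math. Phys.} 372 (2019), 679--711.

\bibitem[BD22]{BD22}
K.~Burdzy and M.~Duarte, Upper bound on the number of collisions of pinned billiard balls, arXiv:2203.09013.

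\bibitem[BFK98]{BFK98}
D.~Burago, S.~Ferleger and A.~Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, \emph{Ann. of Math.} 147 (1998), 695--708.

\bibitem[BI21]{BI21}
D.~Burago and S.~Ivanov, Examples of exponentially many collisions in a hard ball system, \emph{Ergodic Theory Dynam. Systems} 41 (2021), 2754--2769; arXiv:1809.02800.

\bibitem[Bur21]{Bur21}
K.~Burdzy, An improved upper bound on the number of billiard ball collisions, arXiv:2107.10362.

\bibitem[Gr\"u60]{Gru60}
B.~Gr\"unbaum, Partitions of mass-distributions and of convex bodies by hyperplanes, \emph{Pacific J. Math.} 10 (1960), 1257--1261.

\bibitem[Ill89]{Ill89}
R.~Illner, On the number of collisions in a hard sphere particle system in all space, \emph{Transport Theory Statist. Phys.} 18 (1989), 71--86.

\bibitem[Lev65]{Lev65}
A.~Yu. Levin, An algorithm for minimizing convex functions, \emph{Dokl. Akad. Nauk SSSR} 160 (1965), 1244--1247.

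\bibitem[LV07]{LV07}
L.~Lov\'asz and S.~Vempala, The geometry of logconcave functions and sampling algorithms, \emph{Random Structures Algorithms} 30 (2007), 307--358.

\bibitem[New65]{New65}
D.~J. Newman, Location of the maximum on unimodal surfaces, \emph{J. Assoc. Comput. Mach.} 12 (1965), 395--398.

\bibitem[Pr\'e73]{Pre73}
A.~Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973), 335--343.

\bibitem[Qiu26]{Qiu26}
H.~Qiu, Example of exponentially many collisions of identical hard disks in the plane, arXiv:2610.14282.

\bibitem[Sin78]{Sin78}
Ya.~G. Sinai, Billiard trajectories in a polyhedral angle, \emph{Uspekhi Mat. Nauk} 33 (1978), no.~1, 229--230.

\bibitem[Vas79]{Vas79}
L.~N. Vaserstein, On systems of particles with finite-range and/or repulsive interactions, \emph{Comm. Math. Phys.} 69 (1979), 31--56.

\end{thebibliography}

\end{document}
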